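\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\sD}{\mathscr D}
\newcommand{\sL}{\mathscr L}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Det}{\mathrm{det}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\sseq}{\subseteq}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prp}{Proposition}[subsection]
\newtheorem{lem}[prp]{Lemma}
\newtheorem{cor}[prp]{Corollary}

\title[Howe duality and conservation relations for $U_q(\gl_n)$]{Quantized oscillator modules, Howe duality, and the conservation relations for $U_q(\gl_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assume that $q$ is not a root of unity. The oscillator representation of the dual pair $(\mathrm U(k,l),\mathrm U(r,s))$ has a $q$-analogue $\Omega$, on which $U_q(\gl_{k+l})$ and $U_q(\gl_{r+s})$ act by commuting $q$-difference operators. We prove Howe duality for $\Omega$ in all signatures: the simple Harish-Chandra modules of the two quantum groups that are quotients of $\Omega$ are in a canonical bijection. We then prove the Kudla--Rallis conservation relations for this correspondence, together with occurrence in the stable range and theta dichotomy. The doubling zeta integrals of the classical theory are replaced by an algebraic construction in a localized quantum Grassmannian.
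\end{abstract}

\maketitle

\section{Introduction}

The theory of reductive dual pairs rests on two theorems of R.~Howe. The first one~\cite{Ho89a} recasts the First Fundamental Theorem of invariant theory as the assertion that the members of a dual pair generate mutual centralizers in a Weyl algebra. The second one~\cite{Ho89b}, called \emph{Howe duality}, turns this algebraic relation into a correspondence of representations. For the pair $(\mathrm U(k,l),\mathrm U(r,s))$ it states that the irreducible Harish-Chandra modules of the two groups that are quotients of the oscillator representation are matched by a bijection, the \emph{theta correspondence}. The signatures $(r,s)$ at which a given module first enters the correspondence obey the \emph{conservation relations}. These go back to a conjecture of Kudla and Rallis~\cite{KR05} and were proved by Sun and Zhu~\cite{SZ15}.

Letzter, Sahi and Salmasian~\cite{LSS24} quantized the first theorem for the pair $(\gl_m,\gl_n)$, and a super version of their result is given in~\cite{Wa26}. The quantum analogues of the second theorem that are known to us assume that one member of the pair is compact, that is, acts locally finitely. The Fock space is then a direct sum of tensor products; see for example~\cite{NYM93,Zh03,IK02,KL22}. When both members are non-compact there is no such decomposition, and the modules involved generally have neither a highest nor a lowest weight. In this paper we prove Howe duality and the conservation relations in that setting.

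Let $\Bbbk$ be an algebraically closed field of characteristic zero. Fix $q\in\Bbbk^\times$ that is not a root of unity, and a square root $q^{1/2}$. Set $U_m:=U_q(\gl_m)$. A \emph{signature} $(k,l)$ with $k+l=m$ singles out the Levi subalgebra $\cK\cong U_k\otimes U_l$ of $U_m$, which plays the role of a maximal compact subgroup. We write $\Irr_{k,l}$ for the set of isomorphism classes of simple admissible $(U_m,\cK)$-modules (see Subsection~\ref{ss:HC}).

Let $(r,s)$ be a second signature and set $n:=r+s$. We call a position $(i,j)$ of an $m\times n$ matrix \emph{positive} if $i\leq k$ and $j\leq r$, or if $i>k$ and $j>r$. The other positions are \emph{negative}. The \emph{oscillator module}
\[
\Omega=\Omega_{r,s}=\Omega^{k,l}_{r,s}
\]
has a basis $\{x^a\}$ indexed by the integer matrices $a$ with $a_{ij}\geq0$ at the positive positions and $a_{ij}<0$ at the negative ones. It carries commuting actions of $U_m$ and $U_n$, described in Section~\ref{s:Omega}. For $l=s=0$ it is a twist of the quantum matrix algebra $\sD_{m\times n}$ of~\cite{LSS24}, and for $q=1$ the same formulas give the Fock model of the oscillator representation.

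We say that $\pi\in\Irr_{k,l}$ \emph{occurs} in $\Omega$ if $\Hom_{U_m}(\Omega,\pi)\neq0$. In that case the quotient of $\Omega$ by the common kernel of all $U_m$-maps $\Omega\to\pi$ has the form $\pi\boxtimes\Theta(\pi)$ for a $U_n$-module $\Theta(\pi)$. Howe duality takes the following form.

\begin{thmx}\label{thm:A}
Suppose that $\pi\in\Irr_{k,l}$ occurs in $\Omega^{k,l}_{r,s}$.
\begin{itemize}
\item[\rm(i)] The module $\Theta(\pi)$ is admissible and finitely generated, and the center of $U_n$ acts on it by scalars. It has a unique maximal proper submodule. The simple quotient $\theta(\pi)$ is not a subquotient of that submodule.
\item[\rm(ii)] The assignment $\pi\mapsto\theta(\pi)$ is a bijection from the members of $\Irr_{k,l}$ that occur in $\Omega^{k,l}_{r,s}$ onto the members of $\Irr_{r,s}$ that occur in $\Omega^{k,l}_{r,s}$.
\end{itemize}
\end{thmx}

The proof also matches the $\cK$-types of least degree of $\pi$ and $\theta(\pi)$, with their multiplicities. The two central characters are related by~\eqref{eq:capelli}.

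Our second theorem concerns the question of when $\pi$ occurs. The weights of $\pi\in\Irr_{k,l}$ lie either in $\Z^m$ or in $(\Z+\frac12)^m$. We set $T(\pi):=2\Z$ in the first case and $T(\pi):=2\Z+1$ in the second. Then $\pi$ can occur in $\Omega_{r,s}$ only if $r-s\in T(\pi)$. For $t\in T(\pi)$ the \emph{first occurrence index} is
\[
\mathsf n_t(\pi):=\min\{r+s\,:\,r-s=t\text{ and $\pi$ occurs in }\Omega_{r,s}\}.
\]

\begin{thmx}\label{thm:B}
Let $m=k+l\geq1$, let $\pi\in\Irr_{k,l}$, and let $t,t'\in T(\pi)$.
\begin{itemize}
\item[\rm(i)] We have $\mathsf n_t(\pi)\leq 2m+|t|$, and $\pi$ occurs in $\Omega_{r,s}$ whenever $r-s=t$ and $r+s\geq\mathsf n_t(\pi)$.
\item[\rm(ii)] If $t\neq t'$ then $\mathsf n_t(\pi)+\mathsf n_{t'}(\pi)\geq 2m+|t-t'|$.
\item[\rm(iii)] There exists $t_\circ\in T(\pi)$ such that $\mathsf n_{t_\circ}(\pi)+\mathsf n_{t_\circ+2}(\pi)=2m+2$.
\item[\rm(iv)] If $m\in T(\pi)$ then $\pi$ occurs in $\Omega_{r,s}$ for exactly one signature with $r+s=m$.
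\end{itemize}
\end{thmx}

Part (i) consists of occurrence in the stable range and the persistence principle. Parts (ii) and (iii) are the conservation relations, in the form that they take for real unitary groups~\cite[Sec.~7]{SZ15}. Part (iv) is the analogue of Paul's dichotomy theorem~\cite{Pa98}.

The classical proof of (iii) has an analytic core. Doubling zeta integrals and their meromorphic continuation show that every irreducible representation of $\mathrm U(k,l)$ is a quotient of a degenerate principal series of $\mathrm U(m,m)$. We have no such integrals at our disposal. Our third theorem supplies their consequence. In it, $I_n$ is the degenerate principal series of $U_{2m}$ in signature $(m,m)$ that is defined in Section~\ref{s:dps}, and $U_m$ is embedded in $U_{2m}$ on the \emph{middle} indices $l+1,\ldots,l+m$.

\begin{thmx}\label{thm:C}
If $\pi\in\Irr_{k,l}$ and $n\in T(\pi)$, then $\Hom_{U_m}(I_n,\pi)\neq0$.
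\end{thmx}

The idea is that multiplication by a power of one Pl\"ucker coordinate embeds a summand of $I_n$ in a tensor product of a module of highest weight type and a module of lowest weight type. In a generic family this tensor product is induced from $\cK$, so it maps to $\pi$. A Capelli element shows that the map survives restriction, and we then take a leading coefficient.

Several ideas in this paper are borrowed. The deduction of Theorem~\ref{thm:A} from the compact case follows Howe's argument with joint harmonics~\cite{Ho89b}. For real groups, a multiplicity one property like the last assertion of Theorem~\ref{thm:A}(i) is the subject of~\cite{GW26}. The compact case is a $q$-analogue of a theorem of Kashiwara and Vergne~\cite{KV78}, and closely related results appear in~\cite{IK02,KL22}. The plan of the proof of Theorem~\ref{thm:B}, including the device of treating $\pi$ and its dual together, comes from~\cite{KR05,SZ15}. The submodules of $I_n$ were determined by Bershtein~\cite{Be04} for $0<q<1$, and their relation to the classical theta correspondence is due to Lee and Zhu~\cite{LZ98}. We prove what we need about the compact case and about $I_n$. We do not address unitarity, the length of $\Theta(\pi)$, or orthogonal-symplectic pairs.

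Sections~\ref{s:prelim} and~\ref{s:Omega} contain background and the construction of $\Omega$, and Section~\ref{s:A} proves Theorem~\ref{thm:A}. Section~\ref{s:occ} gives criteria for occurrence and non-occurrence, and Section~\ref{s:dps} studies $I_n$. Theorems~\ref{thm:C} and~\ref{thm:B} are proved in Sections~\ref{s:C} and~\ref{s:B}. Section~\ref{s:not} is an index of notation.

\section{Harish-Chandra modules of $U_q(\gl_m)$}\label{s:prelim}

\subsection{Finite dimensional modules}\label{ss:fd}
We use the generators $E_i,F_i,K_{\eps_i}^{\pm1}$ of $U_m$ as in~\cite[Sec.~3.1]{LSS24}. Thus $K_i:=K_{\eps_i}K_{\eps_{i+1}}^{-1}$, the $K_{\eps_i}$ are group-like, and the coproduct satisfies
\[
E_i\mapsto E_i\otimes K_i+1\otimes E_i,\qquad F_i\mapsto F_i\otimes1+K_i^{-1}\otimes F_i.
\]
Set $[a]:=(q^a-q^{-a})/(q-q^{-1})$. A vector has \emph{weight} $\mu\in(\frac12\Z)^m$ if each $K_{\eps_i}$ acts on it by $q^{\mu_i}$. Finite dimensional modules spanned by such vectors are semisimple, and the simple module $V_\la$ of highest weight $\la$ has the classical character (see~\cite{Ja96,KS97}). Tensor product and branching multiplicities are therefore the classical ones.

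We write $\la^*:=(-\la_m,\ldots,-\la_1)$ and $\la+c:=(\la_1+c,\ldots,\la_m+c)$. Partitions are padded with zeros, $\ell(\la)$ is the number of parts, and $V_\la:=0$ if $\ell(\la)>m$. Outer tensor products are denoted by $\boxtimes$. For a unit $z$ of a commutative $\Bbbk$-algebra, $\Det_z$ is the rank one module on which every $K_{\eps_i}$ acts by $z$ and the $E_i,F_i$ act by zero. We set $\Det^c:=\Det_{q^c}$.

Every dominant $\sigma\in\Z^m$ is uniquely of the form $[\alpha,\beta]:=\alpha+\beta^*$ for partitions $\alpha,\beta$ with $\ell(\alpha)+\ell(\beta)\leq m$. Set $\rho_i:=\frac{m+1}2-i$, $\|\sigma\|:=\sum_i|\sigma_i|$ and $C(\sigma):=(\sigma,\sigma+2\rho)$.

\begin{lem}\label{lem:LR}
Let $\la,\mu$ be partitions and suppose that $V_\sigma$ occurs in $V_\la\otimes V_\mu^*$. Then $\|\sigma\|\leq|\la|+|\mu|$ and $C(\sigma)\leq C(\la)+C(\mu)$. Equality in either one forces $\ell(\la)+\ell(\mu)\leq m$ and $\sigma=[\la,\mu]$. Conversely, if $\ell(\la)+\ell(\mu)\leq m$ then $V_{[\la,\mu]}$ occurs exactly once.
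\end{lem}

\begin{proof}
We have $\sigma=\la+w$ for a weight $w$ of $V_\mu^*$. The entries of $w$ are non-positive and $\|w\|=|\mu|$. This gives the first inequality, with equality exactly when $(\la,w)=0$. In that case the positive part of $\sigma$ is $\la$, and by symmetry the negative part is $\mu^*$. For the second inequality, note that $C(\sigma)=C(\la)+C(w)+2(\la,w)$, where $C(w)\leq C(\mu^*)=C(\mu)$ and $(\la,w)\leq0$. Equality again forces $(\la,w)=0$. Finally, $\la+\mu^*$ is the highest weight of the tensor product.
\end{proof}

\subsection{The central polynomial $c_m(u)$}\label{ss:center}
There is a polynomial $c_m(u)$ with coefficients in the center of $U_m$ that acts on every highest weight vector of weight $\la$ by
\begin{equation}\label{eq:c}
\prod_{i=1}^m\big(1-uq^{2(\la_i+\rho_i)}\big).
\end{equation}
It is a normalization of the quantum Capelli determinant of~\cite{NUW94}. We use two further properties, which follow because they hold on all finite dimensional modules. First, $c_m(u)$ acts on a lowest weight vector of weight $\nu$ by $\prod_i(1-uq^{2(\nu_i-\rho_i)})$. Second, it acts on $X\otimes\Det_z$ as $c_m(z^2u)$ acts on $X$.

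\subsection{$(U_m,\cK)$-modules and their tensor products}\label{ss:HC}
Fix a signature $(k,l)$. Let $\cK\cong U_k\otimes U_l$ be generated by all $K_{\eps_i}^{\pm1}$ and by the $E_i,F_i$ with $i\neq k$. Let $\cQ^+$ (respectively, $\cQ^-$) be generated by $\cK$ and $E_k$ (respectively, $F_k$). These are Hopf subalgebras. If $kl=0$ we read $E_k$ and $F_k$ as zero.

A \emph{$\cK$-type} is a module $V_{\sigma_1}\boxtimes V_{\sigma_2}$ whose weights lie in $\Z^m\cup(\Z+\frac12)^m$. A \emph{$(U_m,\cK)$-module} is a $U_m$-module $X$ that is a direct sum of $\cK$-types. It is \emph{admissible} if every isotypic component $X_\sigma$ is finite dimensional. For $\pi\in\Irr_{k,l}$ we have $\mathrm{End}(\pi)=\Bbbk$, the $\cK$-finite dual $\pi^\vee$ belongs to $\Irr_{k,l}$, and the evaluation $\pi^\vee\otimes\pi\to\Bbbk$ is a surjective $U_m$-map. We set
\[
\chi_t:=\Det^{t/2}\boxtimes\Det^{-t/2},\qquad S_\la:=V_\la\boxtimes V_\la^*.
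\]
For a $\cK$-type $\sigma$ consider the generalized Verma modules $M^\pm(\sigma):=U_m\otimes_{\cQ^\mp}\sigma$, where $F_k$ (respectively, $E_k$) acts on $\sigma$ by zero. By the PBW theorem, $M^\pm(\sigma)\cong\cQ^\pm\otimes_\cK\sigma$ as $\cQ^\pm$-modules. As $\cK$-modules,
\[
M^+(\sigma)\cong\bigoplus_\la\sigma\otimes S_\la,\qquad M^-(\sigma)\cong\bigoplus_\la\sigma\otimes S_\la^*,
\]
where $\la$ ranges over partitions.

\begin{lem}\label{lem:tensor}
The following statements hold, as do their versions with the tensor factors reversed.
\begin{itemize}
\item[\rm(i)] $M^+(\sigma)\otimes M^-(\tau)\cong U_m\otimes_\cK(\sigma\otimes\tau)$.
\item[\rm(ii)] If a $U_m$-module $X$ is generated by a $\cQ^-$-submodule $X_0$, and $Y$ is generated by a $\cQ^+$-submodule $Y_0$, then $X_0\otimes Y_0$ generates $X\otimes Y$.
\end{itemize}
They remain true after extension of scalars to a commutative $\Bbbk$-algebra, also for twists of $\sigma$ and $\tau$ by characters of $\cK$ with values in that algebra.
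\end{lem}

\begin{proof}
We use the tensor identity: induction from a Hopf subalgebra commutes with tensoring, on either side, by a module of the larger algebra. Two applications give
\[
M^+(\sigma)\otimes M^-(\tau)\cong U_m\otimes_{\cQ^+}\big(M^+(\sigma)\otimes\tau\big)\cong U_m\otimes_{\cQ^+}\cQ^+\otimes_\cK(\sigma\otimes\tau).
\]
In (ii) we have $X=\cQ^+X_0$, because $U_m=\cQ^+\cQ^-$. By the tensor identity, $X_0\otimes Y_0$ generates $X\otimes Y_0$ over $\cQ^+$, and $X\otimes Y_0$ generates $X\otimes Y$ over $U_m$.
\end{proof}

\section{The oscillator module $\Omega$}\label{s:Omega}

\subsection{The Laurent module $\sL$}\label{ss:L}
Let $\sL$ have a basis $\{x^a\}$ indexed by all integer $m\times n$ matrices, and let $e_{ij}$ be the matrix units. Define
\begin{equation}\label{eq:action}
\begin{aligned}
K_{\eps_i}x^a&:=q^{\sum_ja_{ij}}x^a,\\
E_ix^a&:=\sum_{j}q^{\sum_{p>j}(a_{ip}-a_{i+1,p})}\,[a_{i+1,j}]\,x^{a+e_{ij}-e_{i+1,j}},\\
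F_ix^a&:=\sum_{j}q^{-\sum_{p<j}(a_{ip}-a_{i+1,p})}\,[a_{ij}]\,x^{a-e_{ij}+e_{i+1,j}}.
\end{aligned}
\end{equation}
The generators of $U_n$, which we denote by $K'_{\eps_j},E'_j,F'_j$, act by the transposed formulas.

Let $\sD_{m\times n}$ be the quantum matrix algebra with generators $x_{ij}$ and relations
\begin{gather*}
x_{ij'}x_{ij}=qx_{ij}x_{ij'},\qquad x_{i'j}x_{ij}=qx_{ij}x_{i'j},\qquad x_{i'j}x_{ij'}=x_{ij'}x_{i'j},\\
x_{i'j'}x_{ij}-x_{ij}x_{i'j'}=(q-q^{-1})x_{i'j}x_{ij'}\qquad(i<i',\ j<j').
\end{gather*}
It is a domain, and it is a $U_m\otimes U_n$-module algebra with
\begin{equation}\label{eq:cauchy}
\sD_{m\times n}\cong\bigoplus_\la V_\la\boxtimes V_\la;
\end{equation}
see~\cite{NYM93} and~\cite[Secs.~3.4--3.6]{LSS24}, where $x_{ij}$ is called $\partial_{i,j}$. The monomials $x^a$ with $a\geq0$, ordered row by row, form a basis. By the third relation, ordering them column by column gives the same elements. Applying the coproduct to the columns, or to the rows, shows that the generators act on this basis by~\eqref{eq:action} and its transpose.

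\begin{lem}\label{lem:L}
Formulas~\eqref{eq:action} and their transposes make $\sL$ a $U_m\otimes U_n$-module. If $m\leq n$, then on $\sL\otimes(\Det^{n/2}\boxtimes\Det^{m/2})$ we have
\begin{equation}\label{eq:capelli}
c_n(u)=c_m(u)\prod_{i=1}^{n-m}\big(1-uq^{\,n-m+1-2i}\big).
\end{equation}
The symmetric identity holds if $m\geq n$.
\end{lem}

\begin{proof}
A noncommutative polynomial in the generators acts by $x^a\mapsto\sum_bf_b(a)x^{a+b}$, where the sum is finite and each $f_b$ is a Laurent polynomial in the $q^{a_{ij}}$. Since $q$ is not a root of unity, such an operator is zero if it annihilates all $x^a$ with $a\geq0$. It therefore suffices to check the assertions on $\sD_{m\times n}$. There the relations of $U_m\otimes U_n$ hold, and~\eqref{eq:capelli} follows from~\eqref{eq:c} and~\eqref{eq:cauchy}.
\end{proof}

\subsection{Definition of $\Omega$ and its $\cK$-types}\label{ss:Omega}
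Fix signatures $(k,l)$ and $(r,s)$, set $t:=r-s$, and let $\cK'\sseq U_n$ be the Levi subalgebra of $(r,s)$. Every term of~\eqref{eq:action} that lowers $a_{ij}$ contains the factor $[a_{ij}]$. Hence the $x^a$ with $a_{ij}\geq0$ at all positive positions span a submodule $\sL'$. Those among them with $a_{ij}\geq0$ at some negative position span a submodule $\sL''$. We define
\[
\Omega=\Omega^{k,l}_{r,s}:=(\sL'/\sL'')\otimes(\Det^{n/2}\boxtimes\Det^{m/2}).
\]
The construction is symmetric in the two signatures. From~\eqref{eq:action} we obtain
\begin{align}
\Omega_{r,s}&\cong\Omega_{1,0}^{\otimes r}\otimes\Omega_{0,1}^{\otimes s}&&\text{as a $U_m$-module},\label{eq:cols}\\
\Omega^{k,l}_{r,s}&\cong\Omega^{k,0}_{r,s}\otimes\Omega^{0,l}_{r,s}&&\text{as a $\cK\otimes U_n$-module}.\label{eq:rows}
\end{align}
In~\eqref{eq:rows} the algebra $\cK=U_k\otimes U_l$ acts factorwise, and $U_n$ acts through its coproduct.

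The \emph{degree} of $x^a$ is the sum of the $a_{ij}$ over the positive positions plus the sum of the $-1-a_{ij}$ over the negative ones. It is preserved by $\cK\otimes\cK'$. The \emph{vacuum vector}, of degree zero, spans $\chi_t\boxtimes\chi'$, where $\chi':=\Det^{(k-l)/2}\boxtimes\Det^{(l-k)/2}$. Applying the Cauchy identity to the four blocks of $a$, we see that as a $\cK\otimes\cK'$-module $\Omega$ is the twist by $\chi_t\boxtimes\chi'$ of
\begin{equation}\label{eq:char}
\bigoplus_{\la_1,\mu_1,\la_2,\mu_2}\Big((V_{\la_1}\otimes V_{\mu_1}^*)\boxtimes(V_{\la_2}\otimes V_{\mu_2}^*)\Big)\boxtimes\Big((V_{\la_1}\otimes V_{\mu_2}^*)\boxtimes(V_{\la_2}\otimes V_{\mu_1}^*)\Big).
\end{equation}
The sum is over quadruples of partitions, and a summand has degree $|\la_1|+|\mu_1|+|\la_2|+|\mu_2|$. We say that $\sigma=\chi_t\otimes(V_{\bar\sigma_1}\boxtimes V_{\bar\sigma_2})$ has \emph{label} $(\bar\sigma_1;\bar\sigma_2)$ and \emph{degree} $\deg\sigma:=\|\bar\sigma_1\|+\|\bar\sigma_2\|$. For $\cK'$-types we use $\chi'$ in place of $\chi_t$.

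\subsection{The compact case}

\begin{prp}\label{prp:compact}
Assume that $l=0$ (respectively, $k=0$), and let $\sigma$ be a $\cK$-type of $\Omega$. Then $\Omega_\sigma=\sigma\boxtimes L(\sigma)$ for a simple $U_n$-module $L(\sigma)$. The lowest graded component of $L(\sigma)$ has degree $\deg\sigma$ and is annihilated by $F'_r$ (respectively, $E_r'$).
\end{prp}

\begin{proof}
Let $l=0$. Write $\sigma=V_{\bar\sigma+t/2}$, and set $\rho_i:=\frac{k+1}2-i$ for all $i\geq1$. The operator $F'_r$ lowers the degree by $2$, and the degree of $x^a$ is determined by its $U_n$-weight. Let $X$ be a nonzero subquotient of $L(\sigma):=\Hom_\cK(\sigma,\Omega)$. Then $X$ is graded, and we choose a $\cK'$-type in its lowest degree. By~\eqref{eq:char} this type is $V_{\la+k/2}\boxtimes V_{\mu^*-k/2}$, for partitions $\la,\mu$ such that the $U_k$-module $V_{\bar\sigma}$ occurs in $V_\la\otimes V_\mu^*$.

Its lowest weight vector is a lowest weight vector for $U_n$. If $\nu$ is the weight of this vector, then as multisets
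\[
\big\{\nu_j-\tfrac{n+1}2+j-\tfrac t2\big\}_{j\leq n}=\{\la_i+\rho_i\}_{i\leq r}\cup\{-\mu_i-\rho_i\}_{i\leq s}.
\]
By~\eqref{eq:capelli}, one of this multiset and $\{\bar\sigma_i+\rho_i\}_{i\leq k}$ is obtained from the other by adjoining a multiset that depends only on $k,r,s$. Compare the sums of squares, and subtract the same identity for the vacuum vector. The result is $C(\bar\sigma)=C(\la)+C(\mu)$.

By Lemma~\ref{lem:LR} we get $\bar\sigma=[\la,\mu]$. Thus the chosen $\cK'$-type is determined by $\sigma$, has multiplicity one in $L(\sigma)$, and lies in degree $\deg\sigma$. Since every nonzero subquotient contains it, $L(\sigma)$ is simple.

For $k=0$ use highest weight vectors. The $\cK'$-type is now $V_{\mu^*-l/2}\boxtimes V_{\la+l/2}$. For its highest weight $\nu$, the numbers $\nu_j+\frac{n+1}2-j+\frac t2$ form the multiset $\{\la_i+\rho_i\}_{i\leq s}\cup\{-\mu_i-\rho_i\}_{i\leq r}$, where $\rho_i:=\frac{l+1}2-i$. The rest of the argument is unchanged.
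\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{s:A}

\subsection{Joint harmonics}
For a $\cK$-type $\sigma$ of $\Omega$, let $H_\sigma$ be the component of $\Omega_\sigma$ of degree $\deg\sigma$. For a $\cK'$-type $\sigma'$ define $H'_{\sigma'}$ in the same way.

\begin{lem}\label{lem:harm}
Let $\sigma$ be a $\cK$-type of $\Omega$ with label $([\alpha_1,\beta_1];[\alpha_2,\beta_2])$. The following statements hold, as do those with the two signatures exchanged.
\begin{itemize}
\item[\rm(i)] $\Omega_\sigma$ vanishes in degrees less than $\deg\sigma$, and $\Omega_\sigma=U_nH_\sigma$.
\item[\rm(ii)] The $\cK'$-types of $H_\sigma$ have degree at most $\deg\sigma$. One of degree $\deg\sigma$ exists if and only if
\begin{equation}\label{eq:length}
\ell(\alpha_1)+\ell(\beta_2)\leq r\quad\text{and}\quad\ell(\alpha_2)+\ell(\beta_1)\leq s.
\end{equation}
It is then the type $\sigma'$ with label $([\alpha_1,\beta_2];[\alpha_2,\beta_1])$, and $\sigma\boxtimes\sigma'$ occurs once in $H_\sigma$.
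\end{itemize}
\end{lem}

\begin{proof}
Write $\sigma=\sigma_1\boxtimes\sigma_2$. By~\eqref{eq:rows} we have $\Omega_\sigma=\sigma\boxtimes(L(\sigma_1)\otimes L(\sigma_2))$. Now (i) follows from Proposition~\ref{prp:compact} and Lemma~\ref{lem:tensor}(ii). By~\eqref{eq:char} and Lemma~\ref{lem:LR}, the multiplicity space of $\sigma$ in $H_\sigma$ is
\[
\chi'\otimes\big((V_{\alpha_1}\otimes V_{\beta_2}^*)\boxtimes(V_{\alpha_2}\otimes V_{\beta_1}^*)\big).
\]
A second application of Lemma~\ref{lem:LR} gives (ii).
\end{proof}

\subsection{Completing the proof}
Suppose that $\pi$ occurs in $\Omega$. Let $Y$ be the quotient of $\Omega$ by the common kernel of all $U_m$-maps $\Omega\to\pi$.

\textbf{Step 1.} As a $U_m$-module, $\Omega$ is the direct sum of the $\Omega_{\sigma'}$. Each of them is finitely generated by Lemma~\ref{lem:harm}(i). Since $\pi$ is admissible, $\Hom_{U_m}(\Omega_{\sigma'},\pi)$ is finite dimensional, so $Y_{\sigma'}$ is a finite direct sum of copies of $\pi$. Hence $Y=\pi\boxtimes\Theta$, where $\Theta=\Theta(\pi)$ is an admissible $(U_n,\cK')$-module.

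\textbf{Step 2.} Let $d$ be the least degree of a $\cK$-type of $\pi$. By Lemma~\ref{lem:harm}(i), the vectors of $\Omega$ of degree less than $d$ map to zero in $Y$. Since $H'_{\sigma'}$ generates $\Omega_{\sigma'}$, it follows that every $\cK'$-type of $Y$ has degree at least $d$.

Fix a $\cK$-type $\sigma$ of $\pi$ of degree $d$. The image of $H_\sigma$ generates $\pi_\sigma\boxtimes\Theta\neq0$ over $U_n$, and the $\cK'$-types of degree less than $d$ do not contribute to it. Therefore~\eqref{eq:length} holds, and the image $h$ of $H_\sigma$ in $Y$ is a copy of $\sigma\boxtimes\sigma'$. By Lemma~\ref{lem:harm}(ii) with the signatures exchanged, $h$ is also the image of $H'_{\sigma'}$. Thus
\begin{equation}\label{eq:cyclic}
U_nh=\pi_\sigma\boxtimes\Theta\quad\text{and}\quad U_mh=\pi\boxtimes\Theta_{\sigma'}.
\end{equation}

\textbf{Step 3.} Write $\pi_\sigma=\sigma\otimes W$ and $\Theta_{\sigma'}=\sigma'\otimes W'$, so that $h=(\sigma\boxtimes\sigma')\otimes\zeta$ for some $\zeta\in W\otimes W'$. By~\eqref{eq:cyclic}, $\zeta$ does not lie in $W_0\otimes W'$ or in $W\otimes W_0'$ for proper subspaces $W_0,W_0'$. Hence $\zeta$ defines an isomorphism $W^*\to W'$.

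Let $0\neq w'\in W'$, and choose $\varphi\in W^*$ with $(\varphi\otimes1)\zeta=w'$. Applying $\varphi$ to the first equality of~\eqref{eq:cyclic} shows that $\sigma'\otimes w'$ generates $\Theta$. Consequently no proper submodule of $\Theta$ contains the type $\sigma'$. The sum of all proper submodules is therefore proper, and it has no subquotient isomorphic to the simple quotient $\theta(\pi)$. A central element of $U_n$ has an eigenvector in $W'$, so it acts on $\Theta$ by a scalar. This proves Theorem~\ref{thm:A}(i).

\textbf{Step 4.} For $\pi\in\Irr_{k,l}$ and $\pi'\in\Irr_{r,s}$, the module $\pi\boxtimes\pi'$ is a quotient of $\Omega$ exactly when $\pi'$ is a quotient of $\Theta(\pi)$, that is, when $\pi$ occurs and $\pi'\cong\theta(\pi)$. The first condition is symmetric in the two signatures. This proves Theorem~\ref{thm:A}(ii).\qed

\section{Occurrence and non-occurrence}\label{s:occ}

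\subsection{Modules generated by a one-dimensional $\cK$-type}

\begin{prp}\label{prp:scalar}
Let $r,s\geq0$ and $t=r-s$. Let $X$ be a $(U_m,\cK)$-module that is generated by a copy of $\chi_t$. Assume that $X$ contains no type $\chi_t\otimes S_\la$ for a partition $\la$ with $\ell(\la)>r$, and no type $\chi_t\otimes S_\mu^*$ for a partition $\mu$ with $\ell(\mu)>s$. Then $X$ is a quotient of $\Omega_{r,s}$.
\end{prp}

\begin{proof}
Let $L^+$ be the isotypic component of $\Omega_{r,0}$ for the $\cK'$-type of the vacuum vector. It is a direct summand. By Proposition~\ref{prp:compact} with the signatures exchanged, it is a quotient of $M^+(\chi_r)$. By~\eqref{eq:char} its $\cK$-types are the $\chi_r\otimes S_\la$ with $\ell(\la)\leq r$. Since $M^+(\chi_r)$ is multiplicity free, the kernel $Z^+$ of $M^+(\chi_r)\to L^+$ contains only types with $\ell(\la)>r$. In the same way $\Omega_{0,s}$ has a summand $L^-=M^-(\chi_{-s})/Z^-$, where $Z^-$ contains only types $\chi_{-s}\otimes S_\mu^*$ with $\ell(\mu)>s$.

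By Lemma~\ref{lem:tensor}(i), $X$ is a quotient of $M^+(\chi_r)\otimes M^-(\chi_{-s})$. By Lemma~\ref{lem:tensor}(ii), the submodule $Z^+\otimes M^-(\chi_{-s})$ is generated by $Z^+\otimes\chi_{-s}$, so by hypothesis it maps to zero in $X$. The same holds for $M^+(\chi_r)\otimes Z^-$. Thus $X$ is a quotient of $L^+\otimes L^-$, which is a summand of $\Omega_{r,s}$ by~\eqref{eq:cols}.
\end{proof}

\subsection{Persistence and the lower bound}

\begin{lem}\label{lem:braid}
$\Omega_{r,s}\otimes\Omega_{r',s'}\cong\Omega_{r+r',s+s'}$ as $U_m$-modules.
\end{lem}

\begin{proof}
By~\eqref{eq:cols} it suffices to interchange $\Omega_{1,0}$ and $\Omega_{0,1}$. On $\Omega_{0,1}$ the operator $E_k$ lowers the degree, and the other $E_i$ preserve the finite dimensional graded components. So each vector is annihilated by all sufficiently long monomials in the $E_i$. The quasi-$R$-matrix and its inverse therefore act on the tensor product by finite sums. After a twist by $\Det^{-1/2}$ that makes the weights integral, they give the usual commutativity isomorphism~\cite[Thm~32.1.5]{Lu93}.
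\end{proof}

\begin{cor}\label{cor:pers}
If $\pi$ occurs in $\Omega_{r,s}$, then it occurs in $\Omega_{r+1,s+1}$.
\end{cor}

\begin{proof}
The trivial module is a quotient of $\Omega_{1,1}$ by Proposition~\ref{prp:scalar}. Now use Lemma~\ref{lem:braid}.
\end{proof}

\begin{prp}\label{prp:lower}
If $t,t'\in T(\pi)$ and $t+t'\neq0$, then $\mathsf n_t(\pi)+\mathsf n_{t'}(\pi^\vee)\geq2m+|t+t'|$.
\end{prp}

\begin{proof}
Suppose that $\pi$ occurs in $\Omega_{r,s}$ and $\pi^\vee$ occurs in $\Omega_{r',s'}$, where $r-s=t$ and $r'-s'=t'$. By Lemma~\ref{lem:braid} the trivial module occurs in $\Omega_{r+r',s+s'}$. Its only $\cK$-type has label $((-c)^k;(c^l))$, where $c:=(t+t')/2$. By Step 2 of Section~\ref{s:A}, this label satisfies~\eqref{eq:length}. Hence $s+s'\geq m$ if $c>0$, and $r+r'\geq m$ if $c<0$. In both cases $r+r'+s+s'\geq2m+2|c|$.
\end{proof}

\section{The degenerate principal series $I_n$}\label{s:dps}

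In this section we consider $U_{2m}$ in signature $(m,m)$. Its Levi subalgebra is $\widetilde\cK:=U_m\otimes U_m$, and we abbreviate $E:=E_m$ and $F:=F_m$.

\subsection{The algebras $R$ and $B$}\label{ss:B}
Let $R_d\sseq\sD_{2m\times m}$ be the isotypic component of $\Det^d$ for the action of $U_m$ on the column index. Then $R:=\bigoplus_{d\geq0}R_d$ is a $U_{2m}$-module algebra, the coordinate ring of a quantum Grassmannian. By~\eqref{eq:cauchy} we have $R_d\cong V_{(d^m,0^m)}$.

Let $\Delta_+,\Delta_-\in R_1$ be the quantum minors on the first $m$ rows and on the last $m$ rows. They are a highest and a lowest weight vector. Each commutes with the $x_{ij}$ in its own rows, and by the standard commutation relations for quantum minors~\cite{PW91},
\begin{equation}\label{eq:normal}
x_{ij}\Delta_+=q\Delta_+x_{ij}\quad(i>m),\qquad\Delta_-x_{ij}=qx_{ij}\Delta_-\quad(i\leq m).
\end{equation}
We can therefore form the $\Z$-graded Ore localization $B:=R[\Delta_+^{-1},\Delta_-^{-1}]$. It is again a $U_{2m}$-module algebra. Indeed, automorphisms and skew derivations extend uniquely to $B$, and each defining relation of $U_{2m}$ that involves the $E_i,F_i$ acts by a skew derivation vanishing on $R$.

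Set $\xi:=\Delta_+^{-1}(F\Delta_+)$ and $\eta:=(E\Delta_-)\Delta_-^{-1}$. From~\eqref{eq:normal}, the Leibniz rules, and $E\Delta_+=F\Delta_-=0$, we obtain for $f\in B$ and $i,j\in\Z$
\begin{equation}\label{eq:twist}
\begin{aligned}
E(\Delta_+^if\Delta_-^j)&=\Delta_+^i\big(q^{-j}Ef+[j]f\eta\big)\Delta_-^j,\\
F(\Delta_+^if\Delta_-^j)&=\Delta_+^i\big(q^{-i}Ff+[i]\xi f\big)\Delta_-^j.
\end{aligned}
\end{equation}
Moreover $\Delta_+$ and $\Delta_-$ span the $\widetilde\cK$-modules $\Det\boxtimes1$ and $1\boxtimes\Det$. Thus, if we transport the $U_{2m}$-action along $f\mapsto\Delta_+^if\Delta_-^j$, every element of $U_{2m}$ acts by an operator that is a Laurent polynomial in $q^i$ and $q^j$. In particular, an identity between such operators that holds on a given vector for all large $i=j$ holds for $i=j=0$.

The branching rule for rectangular partitions gives $R_d\cong\bigoplus_{\la\sseq(d^m)}V_\la\boxtimes V_{\la^*+d}$ as a $\widetilde\cK$-module. Since $B_d$ is the union of the $\Delta_+^{-j}R_{d+2j}\Delta_-^{-j}$, it follows that
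\[
B_d=\bigoplus_{\la\in\Z^m\text{ dominant}}B_{d,\la},\qquad B_{d,\la}\cong V_\la\boxtimes V_{\la^*+d}.
\]
Note that $\Delta_+B_{d,\la}=B_{d+1,\la+1}$ and $B_{d,\la}\Delta_-=B_{d+1,\la}$.

\subsection{The action of $E$ and $F$}

\begin{prp}\label{prp:walls}
We have $EB_{d,\la}\sseq\bigoplus_iB_{d,\la+\eps_i}$ and $FB_{d,\la}\sseq\bigoplus_iB_{d,\la-\eps_i}$. Suppose that $\la$ and $\la+\eps_i$ are dominant, and set $y:=\la_i-i+1$.
\begin{itemize}
\item[\rm(i)] The component $B_{d,\la}\to B_{d,\la+\eps_i}$ of $E$ is zero if and only if $y=d$.
\item[\rm(ii)] The component $B_{d,\la+\eps_i}\to B_{d,\la}$ of $F$ is zero if and only if $y=-m$.
\end{itemize}
\end{prp}

\begin{proof}
\textbf{Step 1.} The subalgebra $U_{m-1}\otimes U_{m-1}$ on the first and the last $m-1$ indices commutes with $E$ and $F$. Under it, $B_{d,\la}$ is the multiplicity free sum of the modules $V_\kappa\boxtimes V_{\omega^*+d}$, where $\kappa$ and $\omega$ interlace $\la$. The two components in question can be nonzero only on the summands for which $\kappa$ and $\omega$ interlace both $\la$ and $\la+\eps_i$. Such summands exist; take $\kappa=\omega=(\la_1,\ldots,\la_{m-1})$. Fix one of them, and let $e$ and $f$ be the restrictions of the two components to it. By Schur's lemma each of $e,f$ is zero or bijective.

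\textbf{Step 2.} If $\la\sseq(d^m)$, the summand indexed by $(\kappa,\omega)$ is spanned by the Gelfand--Tsetlin vectors of $R_d$ whose rows of lengths $m-1$, $m$, $m+1$ are $\kappa$, $\la$, $(d,\omega,0)$. The Gelfand--Tsetlin formulas (\cite{UTS89}, \cite[Sec.~7.3]{KS97}) say that $E$ and $F$ change a single entry of the row of length $m$, by $+1$ and $-1$ respectively. When $\la+\eps_i\sseq(d^m)$ as well, they give
\begin{equation}\label{eq:GT}
fe=[d-y]\,[m+y]\,\frac{\prod_{p=1}^{m-1}[\kappa_p-p-y]\,[\omega_p-p-y]}{\prod_{p\neq i}[\la_p-p+1-y]\,[\la_p-p-y]}.
\end{equation}
By the interlacing conditions the fraction is defined and nonzero.

For arbitrary $(d,\la)$, the map $g\mapsto\Delta_+^jg\Delta_-^j$ replaces $(d,\la,\kappa,\omega)$ by $(d+2j,\la+j,\kappa+j,\omega+j)$. For large $j$ this brings us inside $R$, and it does not change the fraction. Polynomial dependence on $q^j$ now proves the first assertion of the proposition, and proves~\eqref{eq:GT} in general.

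\textbf{Step 3.} By~\eqref{eq:twist}, left multiplication by $\Delta_+^j$ identifies $e$ with its counterpart at $(d+j,y+j)$. Right multiplication by $\Delta_-^j$ identifies $f$ with its counterpart at $(d+j,y)$. Taking $j$ large in~\eqref{eq:GT}, we see that $e\neq0$ if $y\neq d$, and that $f\neq0$ if $y\neq-m$. If $y=d$, then at $(d+j,y+j)$ we have $fe=0$ and $f$ is bijective, so $e=0$. The case $y=-m$ is treated in the same way at $(d+j,y)$.
\end{proof}

\subsection{The submodules $J_{r,s}$}\label{ss:I}
For $n\in\Z$ define
\[
I_n:=B_{-n}\otimes\Det^{n/2}.
\]
Its $\widetilde\cK$-types are the $S_\nu$ for dominant $\nu\in(\Z+\frac n2)^m$, each with multiplicity one. By Proposition~\ref{prp:walls}, a step between dominant weights is carried out by $E$ or $F$, with exactly the following exceptions:
\begin{equation}\label{eq:walls}
\nu\to\nu+\eps_i\ \text{ when }\nu_i=i-1-\tfrac n2,\qquad\nu\to\nu-\eps_i\ \text{ when }\nu_i=i-m+\tfrac n2.
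\end{equation}
We set $\nu_i:=+\infty$ for $i\leq0$ and $\nu_i:=-\infty$ for $i>m$. For $r,s\geq0$ and $t=r-s$ define
\[
\Sigma_{r,s}:=\big\{\nu\in(\Z+\tfrac t2)^m\text{ dominant}\,:\,\nu_{r+1}\leq\tfrac t2\leq\nu_{m-s}\big\}.
\]
By Proposition~\ref{prp:scalar}, a module that is generated by a copy of $\chi_t$ and has only types $S_\nu$ with $\nu\in\Sigma_{r,s}$ is a quotient of $\Omega^{m,m}_{r,s}$. For $r+s=n$, let $J_{r,s}\sseq I_n$ be the submodule generated by $\chi_t=S_{(t/2,\ldots,t/2)}$.

\begin{prp}\label{prp:J}
Let $r+s=n$.
\begin{itemize}
\item[\rm(i)] The types of $J_{r,s}$ are the $S_\nu$ with $\nu\in\Sigma_{r,s}$. In particular $J_{r,s}$ is a quotient of $\Omega^{m,m}_{r,s}$, and $J_{r,s}=I_n$ if $r,s\geq m$.
\item[\rm(ii)] If $n\geq m$, then $I_n$ is the sum of the $J_{r',s'}$ with $r'+s'=n$.
\item[\rm(iii)] Let $n\geq m$, and let $Q$ be the quotient of $I_n$ by the sum of the $J_{r',s'}$ with $(r',s')\neq(r,s)$. If $Q\neq0$, then $r,s\leq m$ and $Q$ is a quotient of $\Omega^{m,m}_{m-s,m-r}$.
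\end{itemize}
\end{prp}

\begin{proof}
(i) We have $\frac t2=r-\frac n2=\frac n2-s$. By~\eqref{eq:walls}, no allowed step raises $\nu_{r+1}$ above $\frac t2$ or lowers $\nu_{m-s}$ below $\frac t2$. Conversely, any $\nu\in\Sigma_{r,s}$ is reached from $(\frac t2,\ldots,\frac t2)$ by raising entries of index $i\leq r$ and then lowering entries of index $i>m-s$. None of these steps is excluded by~\eqref{eq:walls}.

(ii) Given $\nu$, let $r'\geq0$ be minimal with $\nu_{r'+1}\leq r'-\frac n2$. Then $r'\leq m\leq n$, and by minimality $\nu_{r'}\geq r'-\frac n2$. For $s':=n-r'$ we have $m-s'\leq r'$, hence $\nu\in\Sigma_{r',s'}$.

(iii) By (ii), $Q$ is generated by the image of $\chi_t$. Let $S_\nu$ be a type of $Q$. Then $\nu$ belongs to $\Sigma_{r,s}$ and to no other $\Sigma_{r',s'}$ with $r'+s'=n$. If $s\geq1$, then $\nu\notin\Sigma_{r+1,s-1}$ forces $\nu_{m-s+1}\leq\frac t2$. If $r\geq1$, then $\nu\notin\Sigma_{r-1,s+1}$ forces $\nu_r\geq\frac t2$. These inequalities hold trivially for $s=0$ and $r=0$ respectively. They imply that $r,s\leq m$ and $\nu\in\Sigma_{m-s,m-r}$. Since $(m-s)-(m-r)=t$, the assertion follows.
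\end{proof}

\section{Proof of Theorem~\ref{thm:C}}\label{s:C}

Let $U\cong U_m$ be the subalgebra of $U_{2m}$ on the indices $l+1,\ldots,l+m$. It inherits the signature $(k,l)$, and its generators $E_k,F_k$ are $E,F$. If $kl=0$, then $U$ is a tensor factor of $\widetilde\cK$, and Theorem~\ref{thm:C} is clear from the types of $I_n$. Assume from now on that $kl\neq0$.

\subsection{Restriction of $R$ to $U$}\label{ss:res}
The subalgebra $\cK_{\mathrm{out}}\cong U_l\otimes U_k$ on the first $l$ and the last $k$ indices commutes with $U$. For dominant $\alpha\in\Z^l$ and $\beta\in\Z^k$, let $B_d[\alpha,\beta]$ be the space of $\cK_{\mathrm{out}}$-highest weight vectors of weight $(\alpha,\beta)$ in $B_d$. It is a direct summand of the $U$-module $B_d$. Define $R_d[\alpha,\beta]$ in the same way. Characters are symmetric under permutations of the indices, so the branching rule used above also gives
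\begin{equation}\label{eq:branch}
R_d\cong\bigoplus_{\mu\sseq(d^m)}V_\mu\boxtimes\big(V_{\mu^*+d}|_{U_l\otimes U_k}\big)\quad\text{as a $U\otimes\cK_{\mathrm{out}}$-module.}
\end{equation}
The branching multiplicities here are Littlewood--Richardson coefficients. Hence for partitions $\alpha,\beta$ we have
\begin{equation}\label{eq:stable}
R_d[\alpha,\beta]\cong\Det^d\otimes V_\alpha^*\otimes V_\beta^*\quad\text{as a $U$-module, provided }\alpha_1+\beta_1\leq d.
\end{equation}

\begin{lem}\label{lem:mult}
Let $\alpha,\beta$ be partitions with $\ell(\alpha)\leq l$ and $\ell(\beta)\leq k$, and let $d_1\geq\alpha_1$ and $d_2\geq\beta_1$. Then multiplication is an isomorphism of $U$-modules
\[
R_{d_1}[\alpha,0]\otimes R_{d_2}[0,\beta]\to R_{d_1+d_2}[\alpha,\beta].
\]
\end{lem}

\begin{proof}
By~\eqref{eq:stable} it suffices to prove injectivity. Write $\sD_{2m\times m}=\sD_1\otimes\sD_2\otimes\sD_3$, where the factors are generated by the first $l$, the middle $m$, and the last $k$ rows. Let $\epsilon:\sD_2\cong\sD_{m\times m}\to\Bbbk$ be the algebra map $x_{ij}\mapsto\delta_{ij}$, and set $\tilde\epsilon:=1\otimes\epsilon\otimes1$. By weights, $f\in R_{d_1}[\alpha,0]$ lies in $\sD_1\sD_2$ and $g\in R_{d_2}[0,\beta]$ lies in $\sD_2\sD_3$. Thus $\tilde\epsilon(fg)=\tilde\epsilon(f)\otimes\tilde\epsilon(g)$, and it is enough to show that $\tilde\epsilon$ is injective on every $R_d$.

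Let $v\in U_m$ act on the column index, and let $S$ be the antipode. For $f\in R_d$, semi-invariance gives
\[
(1\otimes v\otimes1)f=\sum\Det^d(v_{(2)})\,\big(S(v_{(1)})\otimes1\otimes S^{-1}(v_{(3)})\big)f.
\]
So $\tilde\epsilon(f)=0$ implies $\tilde\epsilon((1\otimes v\otimes1)f)=0$ for all $v$. It remains to note that the functionals $g\mapsto\epsilon(vg)$ separate the points of $\sD_2$. Indeed, the resulting map $\sD_2\to U_m^*$ sends the component of degree $e$ onto the space of matrix coefficients of $(\Bbbk^m)^{\otimes e}$. Both spaces have dimension $\sum_{|\la|=e}(\dim V_\la)^2$, and the latter spaces are independent for distinct $e$.
\end{proof}

Let $\Delta_0\in R_1$ be the quantum minor on the middle rows. It spans the $U\otimes\cK_{\mathrm{out}}$-module $\Det\boxtimes1$, and it commutes with $\Delta_\pm$ up to powers of $q$. For $h\geq0$ define a central element of $U$ by
\[
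Z_h:=\prod_{e=0}^{h-1}c_m(q^{m-1-2e}).
\]

\begin{lem}\label{lem:Z}
For $d\geq0$ we have $Z_hR_{d+h}[\alpha,\beta]\sseq\Delta_0^hR_d[\alpha,\beta]$.
\end{lem}

\begin{proof}
Left multiplication by $\Delta_0^h$ embeds $\Det^h\otimes R_d$ in $R_{d+h}$, equivariantly for $U\otimes\cK_{\mathrm{out}}$. By~\eqref{eq:branch}, its image is the sum of the summands with $\mu_m\geq h$. By~\eqref{eq:c}, the element $Z_h$ annihilates the other summands.
\end{proof}

\subsection{The families $N_{1,z}$, $N_{2,z}$ and $Y_z$}\label{ss:fam}
Now let $\alpha\in\Z^l$ and $\beta\in\Z^k$ be arbitrary dominant weights, and let $d_1\geq\alpha_1$ and $d_2\geq\beta_1$ be integers. Consider the increasing unions
\[
N_1:=\bigcup_{j\gg0}\Delta_+^{-j}R_{d_1+j}[\alpha+j,0],\qquad N_2:=\bigcup_{j\gg0}R_{d_2+j}[0,\beta+j]\Delta_-^{-j},
\]
and set $Y:=B_{d_1+d_2}[\alpha,\beta]$. The spaces $\Delta_+^jN_1$ and $N_2\Delta_-^j$ are $U$-stable for every $j\in\Z$. This follows from~\eqref{eq:twist}, because $F\Delta_+\in R_1[(1^l),0]$ and $E\Delta_-\in R_1[0,(1^k)]$. Passing to the limit in Lemma~\ref{lem:mult}, we see that multiplication $N_1\otimes N_2\to Y$ is bijective.

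Set $\cO:=\Bbbk[z^{\pm1}]$, and let $\cO_1$ be its localization at $z=1$. By~\eqref{eq:twist} there are unique $\cO$-linear $U$-actions on
\[
N_{1,z}:=N_1\otimes\cO,\qquad N_{2,z}:=N_2\otimes\cO,\qquad Y_z:=Y\otimes\cO
\]
whose specializations at $z=q^j$ are the actions transported from $\Delta_+^jN_1$, $N_2\Delta_-^j$ and $\Delta_+^jY\Delta_-^j$. Since $(\Delta_+^jf)(g\Delta_-^j)=\Delta_+^j(fg)\Delta_-^j$, multiplication is an isomorphism of $U$-modules
\begin{equation}\label{eq:NN}
N_{1,z}\otimes_\cO N_{2,z}\cong Y_z.
\end{equation}

\begin{prp}\label{prp:Y}
Set $\tau:=V_{\beta^*+d_1+d_2}\boxtimes V_{\alpha^*+d_1+d_2}$.
\begin{itemize}
\item[\rm(i)] Over $\Bbbk(z)$, the module $Y_z$ is isomorphic to $U\otimes_\cK(\tau\otimes\Det_z)$.
\item[\rm(ii)] $Y_z\otimes_\cO\cO_1$ is finitely generated over $U\otimes\cO_1$.
\end{itemize}
\end{prp}

\begin{proof}
\textbf{Step 1.} By~\eqref{eq:stable}, for large $j$ the $U$-module $R_{d_1+j}[\alpha+j,0]$ is simple with highest weight $((d_1+j)^k,\alpha^*+d_1)$. Grade it by \emph{depth}, so that the highest weight vector has depth $0$, $\cK$ preserves depth, and $F$ raises it by one. Multiplication by $\Delta_+$ respects depth, so $N_{1,z}$ is graded. Its part of depth $0$ is
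\[
\tau_{1,z}:=(\Det^{d_1}\otimes\Det_z)\boxtimes V_{\alpha^*+d_1}.
\]
This gives a graded map $M^-(\tau_{1,z})\to N_{1,z}$.

The map from the corresponding generalized Verma module onto $R_{d_1+j}[\alpha+j,0]$ is bijective in depths at most $j+\alpha_l$, since its kernel is generated by $F^{j+\alpha_l+1}$ applied to the highest weight vector. Therefore, in any fixed depth, $\Delta_+^jN_1$ coincides with $R_{d_1+j}[\alpha+j,0]$ for large $j$. In that depth $M^-(\tau_{1,z})\to N_{1,z}$ is a map of free $\cO$-modules of finite rank, and it is bijective at $z=q^j$ for large $j$. Hence $N_{1,z}\cong M^-(\tau_{1,z})$ over $\Bbbk(z)$.

\textbf{Step 2.} By Step 1, $c_m(u)$ acts on $N_{1,z}$ by scalars, and so it does on the fiber $N_1$ at $z=1$. By~\eqref{eq:c}, only finitely many weights can be weights of highest weight vectors in quotients of $N_1$. Choose $e_\circ$ such that none of them has depth greater than $e_\circ$. Then $N_1$ is generated by its part of depth at most $e_\circ$, since otherwise the quotient would contain a highest weight vector of larger depth. By Nakayama's lemma, applied in each depth, $N_{1,z}\otimes_\cO\cO_1$ is also generated by its part of depth at most $e_\circ$. This part is $\cQ^+$-stable and of finite rank.

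\textbf{Step 3.} The same arguments apply to $N_{2,z}$ with lowest weights. The lowest $\cK$-type of $R_{d_2+j}[0,\beta+j]$ is $V_{\beta^*+d_2}\boxtimes\Det^{d_2+j}$. Hence over $\Bbbk(z)$ we have $N_{2,z}\cong M^+(\tau_{2,z})$, where
\[
\tau_{2,z}:=V_{\beta^*+d_2}\boxtimes(\Det^{d_2}\otimes\Det_z).
\]
Over $\cO_1$ the module $N_{2,z}$ is generated by a $\cQ^-$-submodule of finite rank. Since $\tau_{1,z}\otimes\tau_{2,z}=\tau\otimes\Det_z$, both assertions follow from~\eqref{eq:NN} and Lemma~\ref{lem:tensor}.
\end{proof}

\subsection{Completing the proof}
Set $d:=-n$ and $\pi_\circ:=\pi\otimes\Det^{-n/2}$. The weights of $\pi_\circ$ are integral, and we must show that $\Hom_U(B_d,\pi_\circ)\neq0$.

\textbf{Step 1.} Choose a $\cK$-type $V_{\sigma_1}\boxtimes V_{\sigma_2}$ of $\pi_\circ$, and set $\beta:=\sigma_1^*+d$ and $\alpha:=\sigma_2^*+d$. Choose $d_1\geq\alpha_1$ and $d_2\geq\beta_1$ such that $h:=d_1+d_2-d$ is non-negative. Then the type $\tau$ of Proposition~\ref{prp:Y} occurs in $\pi_\circ\otimes\Det^h$. Let $P_z$ be the free $\cO$-module $\pi_\circ\otimes\Det^h\otimes\Det_z$. By Proposition~\ref{prp:Y}(i) there is a nonzero $U$-map
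\[
\Phi:Y_z\otimes_\cO\Bbbk(z)\to P_z\otimes_\cO\Bbbk(z).
\]
By Proposition~\ref{prp:Y}(ii), the orders of the poles at $z=1$ of the vectors in $\Phi(Y_z)$ are bounded.

\textbf{Step 2.} Set $Y':=\Delta_0^hB_d[\alpha,\beta]\sseq Y$. For every $j$ we have
\[
\Delta_+^jY'\Delta_-^j=\Delta_0^hB_{d+2j}[\alpha+j,\beta+j].
\]
This space is $U$-stable, so $Y'_z:=Y'\otimes\cO$ is a submodule of $Y_z$. For $f\in Y$ and large $j$, the element $\Delta_+^jf\Delta_-^j$ lies in $R_{d+2j+h}[\alpha+j,\beta+j]$. By Lemma~\ref{lem:Z}, the specialization of $Z_hf\in Y_z$ at $z=q^j$ then lies in $Y'$. As this holds for infinitely many $j$, we conclude that $Z_hY_z\sseq Y'_z$.

\textbf{Step 3.} By Subsection~\ref{ss:center}, $Z_h$ acts on $P_z$ by a polynomial in $z^2$ with coefficients in $\mathrm{End}_\Bbbk(\pi_\circ)$ whose constant term is the identity. So it acts injectively. Since $\Phi(Z_hf)=Z_h\Phi(f)$, Step 2 shows that $\Phi$ does not vanish on $Y'_z$.

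By Step 1 we can multiply $\Phi$ by a power of $z-1$ so that $\Phi(Y_z')$ lies in $P_z\otimes_\cO\cO_1$ but not in $(z-1)P_z\otimes_\cO\cO_1$. Specializing at $z=1$ gives a nonzero $U$-map
\[
\Det^h\otimes B_d[\alpha,\beta]\cong Y'\to\pi_\circ\otimes\Det^h.
\]
Since $B_d[\alpha,\beta]$ is a direct summand of $B_d$, Theorem~\ref{thm:C} follows.\qed

\section{Proof of Theorem~\ref{thm:B}}\label{s:B}

\subsection{The upper bound}

\begin{prp}\label{prp:upper}
Let $\pi\in\Irr_{k,l}$, and let $n\in T(\pi)$ satisfy $n\geq m$.
\begin{itemize}
\item[\rm(i)] $\pi$ occurs in some $\Omega_{r,s}$ with $r+s=n$, and in every such $\Omega_{r,s}$ with $r,s\geq m$.
\item[\rm(ii)] Either $\pi$ occurs for two distinct signatures with $r+s=n$, or it occurs for a signature with $r+s=2m-n$.
\end{itemize}
\end{prp}

\begin{proof}
By~\eqref{eq:action}, the middle subalgebra $U$ acts only on the middle rows of $\Omega^{m,m}_{r,s}$. So this module restricts to a direct sum of copies of $\Omega^{k,l}_{r,s}$. In particular, if a quotient of $\Omega^{m,m}_{r,s}$ has a nonzero $U$-map to $\pi$, then $\pi$ occurs in $\Omega^{k,l}_{r,s}$.

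Theorem~\ref{thm:C} gives a nonzero $U$-map $\Psi:I_n\to\pi$, and (i) follows from Proposition~\ref{prp:J}(i) and (ii). If $\Psi$ is nonzero on two of the $J_{r,s}$, the first alternative of (ii) holds. Otherwise $\Psi$ factors through one of the modules $Q$ of Proposition~\ref{prp:J}(iii), and $\pi$ occurs in $\Omega_{m-s,m-r}$.
\end{proof}

\subsection{Completing the proof}
Theorem~\ref{thm:B}(i) follows from Proposition~\ref{prp:upper}(i) and Corollary~\ref{cor:pers}. For $t\in T(\pi)$ set $f(t):=\mathsf n_t(\pi)$ and $g(t):=\mathsf n_{-t}(\pi^\vee)$. By Proposition~\ref{prp:lower},
\begin{equation}\label{eq:low}
f(t)+g(t')\geq2m+|t-t'|\quad\text{for }t\neq t'.
\end{equation}

\textbf{Step 1.} Let $a=f(t_1)$ be the minimum of $f$. Proposition~\ref{prp:upper}(i), with $n=m$ or $n=m+1$, gives $a\leq m+1$. Now apply Proposition~\ref{prp:upper}(ii) with $n:=2m+2-a$. The second alternative is impossible because $2m-n<a$. Hence there is $t_2\neq t_1$ with
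\begin{equation}\label{eq:up}
f(t_1)+f(t_2)\leq2m+2.
\end{equation}
The same argument for $\pi^\vee$ gives $t'_1\neq t'_2$ such that $a':=g(t'_1)$ is the minimum of $g$ and $g(t'_1)+g(t'_2)\leq2m+2$.

Both $f(t_1)$ and $f(t_2)$ are at most $2m+2-a$, and one of $t_1,t_2$ differs from $t'_1$. By~\eqref{eq:low} we get $a\leq a'$, and by symmetry $a=a'$.

\textbf{Step 2.} We prove (ii) when $a\leq m$. Then~\eqref{eq:low} forces $t_1=t'_1$, and therefore
\[
f(t)\geq2m-a+|t-t_1|\quad\text{for }t\neq t_1.
\]
This is (ii) for the pairs that contain $t_1$. If $t,t'\neq t_1$, it gives $f(t)+f(t')\geq4m-2a+|t-t'|\geq2m+|t-t'|$.

\textbf{Step 3.} We prove (ii) when $a=m+1$. Then $g(t'_1)=g(t'_2)=m+1$, and after relabeling we may assume that $t'_2\geq t'_1+2$. We have $f(t)\geq m-1+|t-t'_i|$ for all $t$ and for $i=1,2$. Indeed, this is~\eqref{eq:low} if $t\neq t_i'$, and it follows from $f(t)\geq a$ otherwise. So for $t<t'$ we obtain
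\[
f(t)+f(t')\geq2m-2+(t'_2-t)+(t'-t'_1)\geq2m+(t'-t).
\]

\textbf{Step 4.} By (ii) and~\eqref{eq:up} we have $|t_1-t_2|=2$ and $f(t_1)+f(t_2)=2m+2$. This proves (iii). In (iv), existence follows from Proposition~\ref{prp:upper}(i) with $n=m$, and uniqueness follows from (ii).\qed

\section{Appendix: index of notation}\label{s:not}

\noindent\textbf{Introduction:} $\Bbbk$, $U_m$, $\Irr_{k,l}$, $\Theta(\pi)$, $\theta(\pi)$, $T(\pi)$, $\mathsf n_t(\pi)$.

\smallskip\noindent\textbf{Section~\ref{s:prelim}:} $[a]$, $V_\la$, $\la^*$, $\Det_z$, $\Det^c$, $[\alpha,\beta]$, $\|\sigma\|$, $C(\sigma)$, $c_m(u)$, $\cK$, $\cQ^\pm$, $\pi^\vee$, $\chi_t$, $S_\la$, $M^\pm(\sigma)$.

\smallskip\noindent\textbf{Sections~\ref{s:Omega} and~\ref{s:A}:} $\sL$, $\sD_{m\times n}$, $\Omega^{k,l}_{r,s}$, $\cK'$, $\deg\sigma$, $L(\sigma)$, $H_\sigma$.

\smallskip\noindent\textbf{Section~\ref{s:dps}:} $\widetilde\cK$, $E$, $F$, $R_d$, $\Delta_\pm$, $B_{d,\la}$, $I_n$, $\Sigma_{r,s}$, $J_{r,s}$.

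\smallskip\noindent\textbf{Section~\ref{s:C}:} $U$, $\cK_{\mathrm{out}}$, $B_d[\alpha,\beta]$, $\Delta_0$, $Z_h$, $\cO$, $\cO_1$, $N_{1,z}$, $N_{2,z}$, $Y_z$.

\end{document}
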